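\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ee}{\mathsf{e}}
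\newcommand{\ff}{\mathsf{f}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Nm}{\mathrm{N}}

\title[Central values of odd symmetric powers]{Nonvanishing of central values for the odd symmetric powers of a fixed elliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E/\Q$ be an elliptic curve without complex multiplication. Mazur asked how often the central value of $L(s,\Sym^nE)$ can vanish as $n$ varies. We construct curves $E$, with infinitely many $j$-invariants, for which this value is nonzero for every odd $n$ such that the sign of the functional equation is $+1$. For our curves, these are the integers $n\equiv\pm1\pmod 8$. The main step is a $2$-descent over $\Q(\sqrt{-7})$ which treats all odd symmetric powers at once and identifies each Selmer group with the kernel of a skew-symmetric matrix of maximal rank. We pass from Selmer groups to $L$-values by deforming a theta lift $2$-adically.
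\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $E/\Q$ be an elliptic curve without complex multiplication (CM), and let $n=2m-1$ be an odd positive integer. If $\alpha_p$ and $\beta_p$ are the Frobenius eigenvalues of $E$ at a good prime $p$, then the Euler factor of $L(s,\Sym^nE)$ at $p$ is
\[
\prod_{j=0}^n\frac{1}{1-\alpha_p^j\beta_p^{n-j}p^{-s}}.
\]
Newton and Thorne \cite{NT} proved that this $L$-function comes from a cuspidal automorphic representation of $\GL_{n+1}(\A_\Q)$. Its completion is therefore entire and satisfies
\[
\Lambda(s,\Sym^nE)=\varepsilon(\Sym^nE)\,\Lambda(2m-s,\Sym^nE),\qquad \varepsilon(\Sym^nE)\in\{-1,1\}.
\]

L\"obrich, Ma, and Thorner \cite{LMT} assembled the values at $s=1,\ldots,n$ into a polynomial $p_{\Sym^nE}(z)$, and showed for semistable $E$ that its zeros lie on the unit circle. Their motivation was the arithmetic meaning that the Bloch--Kato conjecture \cite{BK} gives to these values. Only one of the values is critical, and only one can vanish, namely the central value $L(m,\Sym^nE)$. It is nonnegative by a theorem of Lapid and Rallis \cite{LR}, but the location of the zeros of $p_{\Sym^nE}(z)$ does not decide whether it is zero.

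Mazur asked whether, for a fixed curve, the central values of the symmetric powers vanish only finitely often (see Conrey and Snaith \cite{CS}). One must of course set aside the zeros forced by the sign. If $E$ has CM, then $L(s,\Sym^nE)$ is a product of Hecke $L$-functions, and the question is really one about the factors. That case was treated by Greenberg \cite{Gr}, and for the curve of conductor $49$ by Rodriguez-Villegas and Zagier \cite{RVZ}. Without CM, the $L$-functions are primitive and their degrees tend to infinity. Martin and Watkins \cite{MW} collected extensive numerical data. The known nonvanishing theorems, however, keep the degree fixed and vary something else. For example, Radziwi\l\l\ and Yang \cite{RY} find nonvanishing character twists in degree $4$, and Dimitrov, Januszewski, and Raghuram \cite{DJR} do so in any even degree when there is a second critical value. To our knowledge, there was no non-CM curve for which $L(m,\Sym^nE)$ was known to be nonzero for infinitely many $n$.

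In this paper, we construct curves for which the question can be answered for every odd $n$. For an integer $r\equiv3\pmod{256}$ and a positive integer $D$, define
\begin{equation}
\label{eqn:curve}
\ell:=\frac{1+7r^2}{64},\qquad E_{r,D}\colon\ y^2=x\,(x^2+7rDx+112\,\ell D^2).
\end{equation}

\begin{theorem}
\label{thm:main}
Suppose that $\ell>1$ is squarefree, and let $E=E_{r,D}$, where $D$ is one of the infinitely many integers that are admissible for $r$ (see Section \ref{sec:admissible}). Then $E$ does not have CM, and for every odd $n=2m-1\geq1$, the following are equivalent.
\begin{enumerate}
\item $L(m,\Sym^nE)\neq0$.
\item $\varepsilon(\Sym^nE)=1$.
\item $n\equiv\pm1\pmod 8$.
\end{enumerate}
\end{theorem}

Admissibility is a finite list of congruences and quadratic residue conditions, so examples can be checked by hand.

\begin{corollary}
\label{cor:main}
There are non-CM elliptic curves $E/\Q$, with infinitely many different $j$-invariants, such that $L(m,\Sym^nE)>0$ for every odd $n$ with $\varepsilon(\Sym^nE)=1$. One of them is
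\[
29\cdot277\cdot7001\;y^2=x\,(x^2-1771x+784112).
\]
\end{corollary}

Theorem \ref{thm:main} rests on two results about Bloch--Kato Selmer groups. Let $K=\Q(\sqrt{-7})$, let $\chi_K$ be its quadratic character, and let $W=(\Sym^nV_2E)(1-m)$, where $V_2E$ is the rational $2$-adic Tate module.

\begin{theorem}
\label{thm:selmer}
Let $E$ be as in Theorem \ref{thm:main}. For every odd $n\geq1$, we have
\[
\dim H^1_f(\Q,W)=\dim H^1_f(\Q,W\otimes\chi_K)=\begin{cases}0&\text{if $n\equiv\pm1\pmod8$},\\ 1&\text{if $n\equiv\pm3\pmod 8$}.\end{cases}
\]
\end{theorem}

The curve $E_{3,1}$ is the CM curve of conductor $49$. Its $n$-th symmetric power has $\lfloor m/2\rfloor$ factors of sign $-1$, so its $L$-function vanishes to at least that order. Our curves have the same $2$-torsion, and a first descent likewise leaves $\lfloor m/2\rfloor$ candidate classes. We show that the true Selmer group is the kernel of a skew-symmetric matrix of this size whose entries decay $2$-adically away from the diagonal. The leading terms of the entries next to the diagonal are all given by one sum of Hilbert symbols, which depends on $n$ only through the parity of $m$. The prime factors of $D$ are chosen, in the spirit of Mazur and Rubin \cite{MR}, to make this sum nonzero. One term then dominates the Pfaffian.

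\begin{theorem}
\label{thm:converse}
Let $E$ be as in Theorem \ref{thm:main}. If $L(m,\Sym^nE)=0$, then $H^1_f(K,W)\neq0$.
\end{theorem}

Implications of this kind are due to Skinner and Urban \cite{SU}, Bella\"iche and Chenevier \cite{BC}, and Wan \cite{Wan}. Their theorems exclude the Hodge--Tate weights $0$ and $1$, both of which occur in $W$. Urban \cite{Ur} treats elliptic curves themselves. (For results in the opposite direction, see \cite{LTXZZ,Peng}.) We follow the strategy of these papers, which goes back to Ribet \cite{Ribet}: one deforms a reducible Galois representation in a cuspidal family and extracts an extension from a lattice. The form that we deform is a theta lift from a definite unitary group. Such lifts were proposed as a source of congruences by Harris, Li, and Skinner \cite{HLS}.

\begin{remark}
We do not prove that the central zero is simple when $n\equiv\pm3\pmod8$, and we say nothing about even $n$. The proof of Theorem \ref{thm:converse} uses the endoscopic classification for unitary groups \cite{KMSW} for one generic parameter. The last results on which that classification depends are supplied by \cite{AGIKMS} and the recent preprint \cite{HD}. Theorem \ref{thm:selmer} uses no automorphic input.
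\end{remark}

Section \ref{sec:curves} contains the local properties of our curves. In Section \ref{sec:prelims}, we define admissibility and set up the lattices used in the descent. We carry out the descent in Section \ref{sec:descent} and prove Theorem \ref{thm:selmer} in Section \ref{sec:selmer}. Theorem \ref{thm:converse} is proved in Section \ref{sec:converse}, and Theorem \ref{thm:main} and Corollary \ref{cor:main} follow in Section \ref{sec:main}.

\section{The curves $E_{r,D}$ and their symmetric powers}
\label{sec:curves}

\subsection{Notation}
Let $\theta=\sqrt{-7}$ and $\varpi=(1+\theta)/2$. The field $K$ has class number one and unit group $\{\pm1\}$, and $2$ splits into $v=(\varpi)$ and $\bar v$. In $K_v=\Q_2$, we have $\theta\equiv11\pmod{64}$. Fix a complex conjugation $c$ and decomposition groups with $G_{\bar v}=cG_vc$. We write $\epsilon$ for the $2$-adic cyclotomic character, which has Hodge--Tate weight $1$.

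Writing $r=3+256k$ gives $\ell=7168k^2+168k+1$, so $\ell\equiv1\pmod{56}$. We always assume that $\ell>1$ is squarefree. Put
\[
t:=\frac{1+r\theta}{2},\qquad \gamma:=t/\bar\varpi^4,\qquad\text{so that}\qquad t+\bar t=1,\quad t\bar t=16\ell,\quad \gamma\bar\gamma=\ell.
\]
In $K_v$ we have $t\equiv17\pmod{32}$, so $t$ and $\bar t=16\ell/t$ are squares there. Thus $\gamma$ is an integer of $K$ with $\gamma\equiv1\pmod8$. Moreover, $\gamma$ is a square modulo $\theta$, and $\bar\gamma$ is a square modulo every prime dividing $\gamma$, because $\bar t=1-t$.

Throughout, $D\equiv1\pmod8$ is a positive squarefree multiple of $\ell$ whose prime factors all split in $K$, and $E=E_{r,D}$. Let $S$ be the set of primes of $K$ dividing $14D$, and let $G_S$ be the Galois group of the maximal extension of $K$ unramified outside $S$. We identify quadratic characters with square classes by Kummer theory.

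\subsection{Reduction, $4$-torsion, and root numbers}

\begin{lemma}
\label{lem:curve}
The following are true.
\begin{enumerate}
\item We have $j(E)=-(16\ell-1)^3/\ell^2$. In particular, $E$ does not have CM.
\item The curve $E$ has good reduction outside $7D$ and is ordinary at $2$. At $7$, inertia acts through a cyclic group of order $4$. At each prime dividing $D$, the curve is a ramified quadratic twist of a semistable curve.
\item Let $\bx\in T_2E$ generate the Tate module of the formal group at $v$, and let $\by=c\bx$. Then $\bx,\by$ is a basis of $T_2E$, the group $G_K$ acts trivially modulo $2$, and the homomorphism $\sigma\mapsto(\sigma-1)/2\bmod2$ is the matrix of quadratic characters
\[
\begin{pmatrix}\theta D&\bar\gamma\\ \gamma&-\theta D\end{pmatrix}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Replacing $(x,y)$ by $(4x,8y+4x)$ gives the model
\[
y^2+xy=x^3+\tfrac{7rD-1}{4}x^2+7\ell D^2x,
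\]
with $c_4=7(16\ell-1)D^2$ and discriminant $-7^3\ell^2D^6$. Parts 1 and 2 follow, since $E$ is the twist of $E_{r,1}$ by $D$.

The roots of the cubic in \eqref{eqn:curve} are $0$, $\alpha=\theta Dt$, and $\bar\alpha$, and we have $\alpha-\bar\alpha=\theta D$. Since $\alpha/4$ is not integral at $v$, the point $(\alpha,0)$ lies in the formal group. Thus $\bx$ and $\by$ reduce to $(\alpha,0)$ and $(\bar\alpha,0)$. The columns of the matrix are the Kummer images of these two points. By the usual formulas of $2$-descent, they are $(\alpha-\bar\alpha,\ \alpha(\alpha-\bar\alpha))$ and $(\bar\alpha(\bar\alpha-\alpha),\ \bar\alpha-\alpha)$.
\end{proof}

Root numbers of symmetric powers are computed in general in \cite{DMW}. Our case is short.

\begin{lemma}
\label{lem:sign}
We have $\varepsilon(\Sym^nE)=(-1)^{m(m-1)/2}$. This is $1$ exactly when $n\equiv\pm1\pmod 8$.
\end{lemma}

\begin{proof}
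The archimedean factor is $\prod_{j=1}^m(-1)^j$. A prime $q\mid D$ contributes $(\frac{-1}{q})^m$, and the product of these is $1$. At $7$, the unitarily normalized Weil representation of $E$ has determinant $1$, and Frobenius inverts the image of inertia. Its image is therefore the quaternion group of order $8$. Hence its $n$-th symmetric power is a sum of $m$ copies of itself. The local root number of $E$ at $7$ is $(\frac{-2}{7})=-1$ by \cite[Proposition 2]{Ro}, so $7$ contributes $(-1)^m$.
\end{proof}

\subsection{Selmer groups}
The representation $W$ has dimension $2m$ and a perfect alternating pairing with values in $\Q_2(1)$. By Serre's open image theorem, it is absolutely irreducible on $G_K$. Let $u$ be the unit root of Frobenius for $E$ at $2$, and let $\nu$ be the unramified character of $G_v$ sending geometric Frobenius to $u$. The constituents of $W|_{G_v}$ are the characters
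\begin{equation}
\label{eqn:chars}
\epsilon^a\nu^{2a-1},\qquad 1-m\leq a\leq m.
\end{equation}
Those with $a\geq1$ make up a $G_v$-stable isotropic subspace $W^+$, which is spanned by the $\bx^i\by^{n-i}$ with $i\geq m$. Since $\nu$ has infinite order, none of the characters \eqref{eqn:chars} is $1$ or $\epsilon$. It follows that
\[
H:=H^1(K_v,W)
\]
has dimension $2m$, and that $H^+:=H^1(K_v,W^+)$ is a subspace of dimension $m$. The cup product is a symmetric form $\langle\ ,\ \rangle$ on $H$, for which $H^+$ is isotropic. It is standard that $H^+=H^1_f(K_v,W)$ (see \cite{Flach}).

For every odd prime $w$ we have $H^0(K_w,W)=0$, by weights if $w\notin S$ and by Lemma \ref{lem:curve} if $w\in S$. Thus $H^1(K_w,W)=0$ by local duality, and
\begin{equation}
\label{eqn:selmer}
H^1_f(K,W)=\{z\in H^1(G_S,W):\ \loc_vz\in H^+,\ \loc_v(cz)\in H^+\}.
\end{equation}
The two eigenspaces of $c$ on this group are $H^1_f(\Q,W)$ and $H^1_f(\Q,W\otimes\chi_K)$.

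\section{Preliminary lemmas and setup}
\label{sec:prelims}

\subsection{Admissible twists}
\label{sec:admissible}
We write $(z/b)$ for the quadratic Jacobi symbol of $K$. If $z$ and $b$ are coprime and prime to $2$, and one of them is $1\bmod 4$, then $(z/b)=(b/z)$.

Let $\fl_1,\ldots,\fl_d$ be the primes dividing $\gamma$. Choose elements $\kappa,\mu,\omega_2,\ldots,\omega_d$ of $\OO_K$, whose norms are distinct primes not dividing $14\ell$, with the following properties.
\begin{enumerate}
\item[(i)] Both $\kappa$ and $\mu$ are $5\bmod v^3$ and $1\bmod\bar v^3$.
\item[(ii)] We have $(\kappa/\theta)=1$ and $(\kappa/\gamma)=(\kappa/\bar\gamma)=-1$.
\item[(iii)] We have $(\mu/\bar\gamma)=1$ and $(\mu/\theta)=(\mu/\gamma)=(\mu/\kappa)=(\mu/\bar\kappa)=-1$.
\item[(iv)] Each $\omega_j$ is $1\bmod8$, is a nonsquare modulo $\fl_1$ and $\fl_j$, and is a square modulo every other prime dividing $7\ell\,\Nm(\kappa\mu\omega_2\cdots\omega_{j-1})$.
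\end{enumerate}
We call $D=\ell\,\Nm(\kappa\mu\omega_2\cdots\omega_d)$ {\it admissible} for $r$. Every ray class of $K$ contains infinitely many primes of degree one, so these elements can be chosen one after another in infinitely many ways. An admissible $D$ satisfies the assumptions of Section \ref{sec:curves}. From now on, $D$ is admissible.

\begin{lemma}
\label{lem:spin}
If $b\in\OO_K$ is $1\bmod4$ and has prime norm $q\neq7$, then $(\bar b/b)=(b/\theta)$.
\end{lemma}

\begin{proof}
Write $b=A+B\theta$ with $A,B\in\Z$. Then $B$ is even, $A\equiv1+B\pmod4$, and $q=A^2+7B^2$. Since $\bar b\equiv2A\pmod b$, quadratic reciprocity gives
\[
(\bar b/b)=\Big(\frac2q\Big)\Big(\frac{7}{|A|}\Big)=\Big(\frac2q\Big)(-1)^{(A-1)/2}\Big(\frac A7\Big).
\]
The first two factors on the right both equal $(-1)^{B/2}$.
\end{proof}

By reciprocity and Lemma \ref{lem:spin}, $\omega_j$ is a square at every prime of $S$ other than $\omega_j$, $\fl_1$, and $\fl_j$. In the same way, for $z\neq b$ in $\{-1,\varpi,\bar\varpi,\theta,\gamma,\bar\gamma,\kappa,\bar\kappa,\mu,\bar\mu\}$, we obtain the table
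\begin{equation}
\label{eqn:table}
\begin{array}{c|l}
b&\text{the $z$ with $(z/b)=-1$}\\ \hline
\gamma&\kappa,\ \bar\kappa,\ \mu\\
\kappa&\varpi,\ \gamma,\ \bar\gamma,\ \mu,\ \bar\mu\\
\mu&\varpi,\ \theta,\ \gamma,\ \kappa,\ \bar\kappa,\ \bar\mu\\
\theta&-1,\ \mu,\ \bar\mu
\end{array}
\end{equation}
The rows for $\bar\gamma$, $\bar\kappa$, and $\bar\mu$ follow by conjugation. At $v$, the elements $\gamma,\bar\gamma,\bar\kappa,\bar\mu$, and $D$ are squares, and
\begin{equation}
\label{eqn:at_v}
(\varpi,\bar\varpi,\theta,\kappa,\mu)=(6,3,3,5,5)\quad\text{in }\Q_2^\times/\Q_2^{\times2}.
\end{equation}

\subsection{Cohomology of lattices}
Let $\LL/\Q_2$ be a finite extension containing the square roots of the binomial coefficients $\binom na$. Denote its ring of integers, maximal ideal, and residue field by $\OO$, $\mm$, and $\F$. Until the end of Section \ref{sec:selmer}, we extend the scalars of $W$ to $\LL$.

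Let $\G$ be one of $G_S$, $G_v$, $G_{\bar v}$, and write $H^i(\G)=H^i(\G,\F_2)$. The group $H^1(G_S)$ consists of the $S$-units modulo squares, and $H^2(G_S)$ is the $2$-torsion in the Brauer group of the $S$-integers. In particular, an element of $H^2(G_S)$ is determined by its local invariants. In all three cases, $\dim H^1(\G)-\dim H^2(\G)=2$.

By a {\it pair}, we mean a finite-dimensional $\F$-vector space $N$ together with an element $X\in H^1(\G)\otimes\mathrm{End}(N)$ such that
\begin{equation}
\label{eqn:complex}
N\xrightarrow{\ X\ }H^1(\G)\otimes N\xrightarrow{\ \partial\ }H^2(\G)\otimes N,\qquad \partial s:=X\cup s+(-1)\cup s,
\end{equation}
is a complex. Let $\hh(\G,N)$ be its middle cohomology. We call the pair {\it regular} if the first map is injective and the second is surjective. By counting dimensions, this happens exactly when $\dim\hh(\G,N)=\dim N$. An extension of regular pairs is regular, and $\hh$ is exact on short exact sequences of regular pairs.

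If $\G$ acts on an $\OO$-lattice $P$ and acts trivially on $P/2P$, then $\bar P=P/\mm P$ is a pair, with $X(\sigma)=(\sigma-1)/2$. Let $\HH(\G,P)$ be the image of $H^1(\G,P)$ in $H^1(\G,P\otimes\LL)$.

\begin{lemma}
\label{lem:bockstein}
If $\bar P$ is regular, then reduction of cocycles induces an isomorphism
\[
\HH(\G,P)/\mm\HH(\G,P)\cong\hh(\G,\bar P).
\]
\end{lemma}

\begin{proof}
Cocycles factor through the maximal pro-$2$ quotient of $\G$, whose second cohomology with $\F_2$ coefficients injects into $H^2(\G)$. A minimal presentation of this quotient, with $a$ generators and $b$ relations, gives a complex $P\to P^a\to P^b$ whose middle cohomology is $H^1(\G,P)$. Both maps are divisible by $2$, because every homomorphism $\G\to P/2P$ is a cocycle. Divide them by $2$. Modulo $2$, the new maps are the connecting homomorphisms of
\[
0\to P/2P\to P/4P\to P/2P\to0.
\]
These send $p$ to $Xp$, and $\chi\otimes p$ to $(X\cup\chi)p+(\chi\cup\chi)p$. Since $\chi\cup\chi=(-1)\cup\chi$, the new maps reduce modulo $\mm$ to those of \eqref{eqn:complex}. By regularity, the first is a split injection and the second is surjective. The new middle cohomology is therefore free and commutes with reduction. It is the quotient of the cocycles by the saturation of the coboundaries, which is $\HH(\G,P)$.
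\end{proof}

Since the isomorphism is defined on cocycles, it respects maps of lattices, localization, the action of $c$, and local cup products.

\subsection{A family of lattices in $W$}
Let $\ee=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ and $\ff=\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$. Define a pair $V$ by
\begin{equation}
\label{eqn:X}
V:=\F\bx\oplus\F\by,\qquad X:=\begin{pmatrix}(-1)^{m-1}\theta D&\bar\gamma\\ \gamma&(-1)^m\theta D\end{pmatrix}.
\end{equation}
We give $V$ the alternating form with $\langle\bx,\by\rangle=1$, and we let $c$ act on $V$ as $\ee+\ff$. Also define
\[
V':=V\oplus V,\qquad X':=\begin{pmatrix}X&0\\Y&X\end{pmatrix},\qquad Y:=\bar\gamma\otimes(1+\ff).
\]

The vectors $e_a=\binom na^{1/2}\bx^a\by^{n-a}$ with $0\leq a\leq n$ form a basis of $W$. We have $ce_a=\pm e_{n-a}$, and we scale the pairing so that $\langle e_a,e_{n-a}\rangle=\pm1$. All other pairings of basis vectors vanish. The Lie algebra acts by
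\[
\ee\,e_{a-1}=d_ae_a,\qquad \ff\,e_a=d_ae_{a-1},\qquad d_a^2=a(2m-a).
\]
Note that $d_a\equiv1\pmod\mm$ for odd $a$, while $d_a\in2\OO$ for even $a$. For $0\leq i\leq j\leq m-1$, put
\[
i^*:=m-1-i,\qquad \delta_{ij}=\delta_{ji}:=d_{2i+2}\,d_{2i+4}\cdots d_{2j},
\]
so that $\delta_{ii}=1$ and $\delta_{i^*j^*}=\delta_{ij}$. We will often use the triangle inequality
\begin{equation}
\label{eqn:triangle}
\delta_{il}\delta_{lj}=\delta_{ij}\ \text{ if $l$ lies weakly between $i$ and $j$},\qquad \delta_{il}\delta_{lj}\in\mm\,\delta_{ij}\ \text{ otherwise}.
\end{equation}
Define the lattices
\[
P_i:=\bigoplus_{j=0}^{m-1}\delta_{ij}\,(\OO e_{2j+1}\oplus\OO e_{2j}),\qquad 0\leq i\leq m-1.
\]
We call the image in $\bar P_i$ of the $j$-th summand its {\it $j$-th block}. We identify it with $V$ by sending $\delta_{ij}e_{2j+1}$ to $\bx$ and $\delta_{ij}e_{2j}$ to $\by$.

\begin{lemma}
\label{lem:lattices}
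The following are true.
\begin{enumerate}
\item The group $G_K$ preserves $P_i$ and acts trivially on $P_i/2P_i$. Also, $cP_i=P_{i^*}$.
\item The filtration of $\bar P_i$ by the distance of the blocks from $i$ is a filtration of pairs, and each block gives a graded piece $V$. The blocks $i$ and $i+1$ form a quotient isomorphic to $V'$.
\item We have $\langle P_{i^*},P_j\rangle\subset\delta_{ij}\OO(1)$. The pairing of $\bar P_{i^*}$ with $\bar P_i$ factors through the blocks $i^*$ and $i$, on which it is the pairing of $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:curve}, $\sigma\in G_K$ acts on $T_2E$ as $\exp(2b'\ff)\,\mathrm{diag}(t_1,t_2)\exp(2b\ee)$ with $b,b'\in\Z_2$. The diagonal factor multiplies $e_a$ by $t_1^{a+1-m}t_2^{m-a}$. Modulo $4$, this is $t_1$ if $a\equiv m\pmod2$ and $t_2$ otherwise. The operators $\ee$ and $\ff$ preserve $P_i$. For $k\geq1$, the number $2^k/k!$ lies in $2\Z_2$, and it lies in $4\Z_2$ unless $k$ is a power of $2$. This proves Part 1. It also shows that $(\sigma-1)/2$ acts on $\bar P_i$ as the diagonal part of \eqref{eqn:X} on each block, plus
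\begin{equation}
\label{eqn:offdiag}
\bar\gamma\otimes(\ee+\ee^2+\ee^4+\cdots)+\gamma\otimes(\ff+\ff^2+\ff^4+\cdots).
\end{equation}
On $\bar P_i$, the operators $\ee$ and $\ff$ shift the basis by one step, except that a step into a block closer to $i$ gives zero. From block $i$ to block $i+1$, the operator $\ee$ sends $\bx$ to $\by$, and $\ee^2$ is the identity. This gives Part 2. Part 3 follows from \eqref{eqn:triangle}.
\end{proof}

\section{A $2$-descent over $K$}
\label{sec:descent}

All of the arithmetic in Theorem \ref{thm:selmer} is contained in the next proposition. Put $(\ba,\bb)=(\bx,\by)$ if $m$ is odd, and $(\ba,\bb)=(\by,\bx)$ if $m$ is even. We write $[\ ,\ ]_w$ for the Hilbert symbol with values in $\F_2$, and $\langle\ ,\ \rangle_w$ for its tensor product with the pairing on $V$.

At $v$, the matrix $X$ is diagonal, and it acts on $\ba$ by the class of $3$ and on $\bb$ by the class of $5$. Both lines are regular pairs, and $\hh(G_v,V)$ has the basis
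\begin{equation}
\label{eqn:eta_phi}
\eta:=6\otimes\bb,\qquad\phi:=(-1)\otimes\ba,\qquad\text{with}\quad\langle\eta,\eta\rangle_v=0,\quad\langle\phi,\eta\rangle_v=1.
\end{equation}

\begin{proposition}
\label{prop:descent}
There is a cocycle $s\in H^1(G_S)\otimes V$ with the following properties.
\begin{enumerate}
\item The classes of $s$ and $cs$ form a basis of $\hh(G_S,V)$. In particular, $V$ is regular.
\item We have $\loc_vs=\eta$ in $\hh(G_v,V)$ and $\loc_{\bar v}s=0$ in $\hh(G_{\bar v},V)$.
\item If $(s,s_1)$ is a cocycle for $V'$, then $\langle s_1,cs\rangle_{\bar v}=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
We solve $\partial s=0$, which consists of one equation in $V$ for each $w\in S$. Since $\ord_\theta X$ is the identity matrix, each class has a unique representative with $\ord_\theta s=0$.

We first eliminate the $\omega_j$. At $\omega_j$, the elements $-1$, $\gamma$, $\bar\gamma$, and $\theta D/\omega_j$ are squares, so the equation is $[\omega_j,s]_{\omega_j}=0$. By the product formula, this says that $\ord_{\fl_j}s=\ord_{\fl_1}s$. The equations at the $\omega_j$ and $\bar\omega_j$ therefore hold exactly when
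\[
s=\sum_zz\otimes u_z,\qquad z\in\{-1,\varpi,\bar\varpi,\gamma,\bar\gamma,\kappa,\bar\kappa,\mu,\bar\mu\}\cup\{\omega_j,\bar\omega_j:2\leq j\leq d\},
\]
with $u_z\in V$. The unknown $u_{\omega_j}$ occurs only in the equations at $\fl_1$ and $\fl_j$, both times with the invertible coefficient $1+\ff$. So the equations at $\fl_2,\ldots,\fl_d$ determine the $u_{\omega_j}$, and what remains is the sum of the equations at all of the $\fl_j$. The same applies to the conjugates.

By \eqref{eqn:table}, this sum and the equations at $\kappa$, $\mu$, and $\theta$ are
\begin{align*}
u_\gamma&=(1+\ff)(u_\kappa+u_{\bar\kappa}+u_\mu),\\
(\ee+\ff)u_\kappa&=u_\varpi+u_\gamma+u_{\bar\gamma}+u_\mu+u_{\bar\mu},\\
(1+\ff)u_\mu&=u_\varpi+u_\gamma+u_\kappa+u_{\bar\kappa}+u_{\bar\mu},\\
u_{-1}&=u_\mu+u_{\bar\mu}.
\end{align*}
The equations at $\bar\gamma$, $\bar\kappa$, and $\bar\mu$ are obtained by conjugating the subscripts and exchanging $\ee$ and $\ff$. Put $\Sigma=u_\kappa+u_{\bar\kappa}$, and recall that $\ee+\ff=c$ on $V$. After we substitute for $u_\gamma$ and $u_{\bar\gamma}$, the system is equivalent to
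\begin{equation}
\label{eqn:solution}
\begin{gathered}
c\Sigma=u_\varpi+u_{\bar\varpi},\qquad u_{\bar\mu}=u_\varpi+\ff\Sigma,\qquad u_\mu=u_{\bar\varpi}+\ee\Sigma,\\
cu_\kappa=u_{\bar\varpi}+\ff u_\mu+\ee u_{\bar\mu},\qquad u_{-1}=0.
\end{gathered}
\end{equation}
This has exactly one solution for each choice of $u_\varpi$ and $u_{\bar\varpi}$. By \eqref{eqn:at_v}, the equation at $v$ says that $u_\varpi\in\F\bb$ and $u_{\bar\varpi}\in\F\ba$, and the equation at $\bar v$ says the same. Hence $\dim\hh(G_S,V)=2$.

Let $s$ be the solution with $u_\varpi=\bb$ and $u_{\bar\varpi}=0$. Part 1 is then clear. By \eqref{eqn:solution},
\[
u_\kappa=u_\mu=u_{\bar\mu}=\ee\ba,\qquad u_{\bar\kappa}=\ee\ba+\ba.
\]
By \eqref{eqn:at_v}, the localization of $s$ at $v$ is $6\otimes\bb$. Its localization at $\bar v$ is $3\otimes\bb+5\otimes\ba$, which is the coboundary $X(\ba+\bb)$. This proves Part 2.

Since $Y$ vanishes at $\bar v$, Part 3 is unaffected if we add a coboundary to $(s,s_1)$. We replace $s$ by $s+X\ee\ba$. At an odd prime $w\in S$, the matrix $\ord_wX$ is one of $1$, $1+\ee$, $1+\ff$. It is invertible, so the local version of \eqref{eqn:complex}, whose terms have dimensions $2,4,2$, is exact. Thus at every $w\in S$ other than $v$, we have $s=X\xi_w$ for some $\xi_w\in V$. Comparing valuations gives
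\begin{equation}
\label{eqn:xi}
\xi_w=\ba\ \text{ for }w\mid\gamma\bar\gamma\bar\kappa,\qquad\xi_w=0\ \text{ for }w\mid\kappa\mu\bar\mu.
\end{equation}
It follows that $cs=X(c\xi_{\bar w})$ at each $w\neq\bar v$ in $S$. The trace of $X$ is the class of $-1$, so the adjoint of $X$ is the operator $\partial$. Since $\partial s_1=Y\cup s$, the product formula gives
\[
\langle s_1,cs\rangle_{\bar v}=\sum_{w\neq\bar v}\langle s_1,X(c\xi_{\bar w})\rangle_w=\sum_{w\neq\bar v}\big\langle(1+\ff)[\bar\gamma,s]_w,\ c\xi_{\bar w}\big\rangle.
\]
The symbol $[\bar\gamma,s]_w$ vanishes where $\bar\gamma$ is a square and where $\xi_w=0$. This leaves $w=\bar\kappa$, where it equals $\ba$, and the primes dividing $\bar\gamma$, over which its sum is $\ba$ by the product formula. By \eqref{eqn:xi}, the total is $\langle(1+\ff)\ba,\bb\rangle$. This equals $1$ both for $\ba=\bx$ and for $\ba=\by$.
\end{proof}

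\section{Proof of Theorem \ref{thm:selmer}}
\label{sec:selmer}

\subsection{Bases}
By Lemma \ref{lem:lattices} and Proposition \ref{prop:descent}, each $\bar P_j$ is regular. Lemma \ref{lem:bockstein} and projection to the $j$-th block give a surjection $\HH(\G,P_j)\to\hh(\G,V)$. We call the image of a class its {\it leading term}.

\begin{lemma}
\label{lem:basis}
For each $j$, let $\zeta_j,\zeta_j'\in\HH(\G,P_j)$ be classes whose leading terms form a basis of $\hh(\G,V)$. Then for each $i$, the classes $\delta_{ij}\zeta_j$ and $\delta_{ij}\zeta'_j$, for $0\leq j\leq m-1$, form a basis of $\HH(\G,P_i)$.
\end{lemma}

\begin{proof}
By \eqref{eqn:triangle}, multiplication by $\delta_{ij}$ maps $P_j$ into $P_i$. Modulo $\mm$, it is the identity on the $j$-th block, and it sends every other block to zero or to a block farther from $i$. Since $\hh$ is exact, the classes reduce to a basis of $\hh(\G,\bar P_i)$ adapted to the filtration of Lemma \ref{lem:lattices}. Now apply Nakayama's lemma.
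\end{proof}

Let $I=\{j:j>j^*\}$. This is an interval of $\lfloor m/2\rfloor$ integers. Choose $\eta_j,\phi_j\in\HH(G_v,P_j)$ with leading terms $\eta$ and $\phi$, so that together they form a basis of $H$. We may arrange that
\begin{equation}
\label{eqn:Hplus}
\{\eta_j:j\in I\}\cup\{\phi_j:j\geq j^*\}\quad\text{is a basis of }H^+.
\end{equation}
Indeed, \eqref{eqn:offdiag} vanishes at $v$, so the reduction of $P_j\cap W^+$ is a sum of regular lines. It contains the whole $j$-th block if $j\in I$. If $j=j^*$, then $m$ is odd and it contains the line $\F\bx=\F\ba$ of that block. Applying Lemma \ref{lem:bockstein} to $P_j\cap W^+$ gives the required $m$ classes in $H^+$.

Next, choose $z_i\in\HH(G_S,P_i)$ with leading term $s$. Then $cz_i\in\HH(G_S,P_{i^*})$ has leading term $cs$, so the $z_i$ and $cz_i$ form a basis of $H^1(G_S,W)$. Fix a sign, and put
\[
\lambda_i:=\loc_v(z_i\pm cz_i).
\]
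By \eqref{eqn:selmer}, the corresponding eigenspace of $H^1_f(K,W)$ is the space of linear relations among $\lambda_0,\ldots,\lambda_{m-1}$ modulo $H^+$. For two global classes in the same eigenspace, the local cup products at $v$ and $\bar v$ are equal, and those at all other places vanish. Global reciprocity therefore gives
\begin{equation}
\label{eqn:isotropic}
\langle\lambda_i,\lambda_j\rangle=0\qquad\text{for all }i,j.
\end{equation}

\subsection{The sizes of the coordinates}
Write $|j|=\max(j,j^*)$ and $\Delta_{ij}=\delta_{|i|,|j|}$. Then $\Delta_{ij}$ divides both $\delta_{ij}$ and $\delta_{i^*j}$, and $\Delta_{ij}=\delta_{ij}$ for $i,j\in I$. Consider matrices whose rows and columns are labeled by block indices, possibly with repetition. We call such a matrix {\it small} if every entry with labels $(i,j)$ lies in $\mm\cap\Delta_{ij}\OO$. By \eqref{eqn:triangle}, a product of small matrices is small. Moreover,
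\begin{equation}
\label{eqn:product}
\text{its entries with labels $(i,j)$ lie in $\mm\,\Delta_{ij}$ whenever $|j|=|i|+1$.}
\end{equation}
To see this, consider the term with intermediate label $l$. If $|l|$ equals $|i|$ or $|j|$, then one factor lies in $\mm$ and the other in $\Delta_{ij}\OO$. Otherwise, the second case of \eqref{eqn:triangle} applies.

\begin{lemma}
\label{lem:coordinates}
The matrix of coordinates of the vectors $\lambda_i-\eta_i$ in the basis $\{\eta_j,\phi_j\}$ is small. If $i,i+1\in I$, then the coefficient of $\phi_{(i+1)^*}$ in $\lambda_i$ lies in $\delta_{i,i+1}\OO^\times$.
\end{lemma}

\begin{proof}
By Part 2 of Proposition \ref{prop:descent}, the classes $\loc_vz_i-\eta_i\in\HH(G_v,P_i)$ and $\loc_v(cz_i)\in\HH(G_v,P_{i^*})$ have leading term zero. The first claim now follows from Lemma \ref{lem:basis}.

The coefficient of $\phi_{(i+1)^*}$ in $\loc_vz_i$ is divisible by $\delta_{i,(i+1)^*}=\delta_{i,i^*}\delta_{i,i+1}$, so it lies in $\mm\,\delta_{i,i+1}$. To treat $cz_i$, represent the image of $z_i$ in $\hh(G_S,V')$ by a cocycle $(s,s_1)$. Its localization at $\bar v$ is the class of $(0,s_1)$. Apply $c$, and pass to the quotient of $\bar P_{i^*}$ formed by the blocks $i^*$ and $(i+1)^*$. There $\loc_v(cz_i)$ becomes the class of $cs_1$ in the block $(i+1)^*$. By \eqref{eqn:eta_phi}, the coefficient of $\phi$ in this class is
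\[
\langle cs_1,\eta\rangle_v=\langle s_1,cs\rangle_{\bar v}=1.
\]
Hence the coefficient of $\delta_{i,i+1}\phi_{(i+1)^*}$ in $\loc_v(cz_i)$ is a unit.
\end{proof}

\subsection{The Pfaffian}

\begin{proof}[Proof of Theorem \ref{thm:selmer}]
Change the basis of $H$ by replacing $\eta_j$ with $\lambda_j$ for each $j\notin I$. The transition matrix is the identity plus a small matrix, and by the geometric series, so is its inverse. By \eqref{eqn:product}, both claims of Lemma \ref{lem:coordinates} remain true in the new basis. Using \eqref{eqn:Hplus}, we may therefore write, for each $i\in I$,
\begin{equation}
\label{eqn:decomp}
\lambda_i-\sum_{j\notin I}a_{ij}\lambda_j=\lambda_i^++\psi_i,\qquad\lambda_i^+\in H^+,\qquad\psi_i=\sum_{j\in I}C_{ij}\phi_{j^*}.
\end{equation}
Here the coordinates of the $\lambda_i^+-\eta_i$ form a small matrix, $C$ is small, and $C_{i,i+1}\in\delta_{i,i+1}\OO^\times$. The $\lambda_j$ with $j\notin I$ and the $\phi_{j^*}$ with $j\in I$ form a basis of $H/H^+$. Thus the dimension that we seek is the corank of $C$.

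For $i,j\in I$, define
\[
M_{ij}:=\langle\phi_{i^*},\lambda_j^++\tfrac12\psi_j\rangle,\qquad B_{ij}:=\langle\psi_i,\lambda_j^++\tfrac12\psi_j\rangle,
\]
so that $B=CM$. Since $H^+$ is isotropic, \eqref{eqn:isotropic} and \eqref{eqn:decomp} give
\[
B_{ij}+B_{ji}=\langle\lambda_i^++\psi_i,\lambda_j^++\psi_j\rangle=0.
\]

We claim that $M-1$ is small. By Part 3 of Lemma \ref{lem:lattices}, the pairing of $\phi_{i^*}$ with $\eta_l$ or $\phi_l$ lies in $\delta_{il}\OO$, and $\langle\phi_{i^*},\eta_i\rangle\equiv1\pmod\mm$. This handles the term $\lambda_j^+$. For the other term, let $l\in I$. Then $\delta_{il^*}=\delta_{il}\delta_{kk^*}$ with $k=\min(i,l)$, and $\delta_{kk^*}\in2\OO$. Hence $\frac12\langle\phi_{i^*},\phi_{l^*}\rangle\in\delta_{il}\OO$. Since $C$ is small, the claim follows.

Thus $M$ is invertible, and $B$ has the same corank as $C$. Applying \eqref{eqn:product} to $B=C+C(M-1)$, we find that $B$ is a skew-symmetric matrix with
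\[
B_{ij}\in\delta_{ij}\OO,\qquad B_{i,i+1}\in\delta_{i,i+1}\OO^\times.
\]

Suppose that $\#I$ is even. The Pfaffian of $B$ is a signed sum over the perfect matchings of $I$. Number the gaps between consecutive elements of $I$ from the left. An odd number of elements lie to the left of each odd-numbered gap, so every matching has a pair that crosses this gap. The matching of consecutive elements crosses each odd-numbered gap once and crosses no other gap. Every other matching also crosses an even-numbered gap. The term of the consecutive matching is therefore nonzero and has strictly smaller valuation than all other terms. Hence $B$ is invertible.

If $\#I$ is odd, then $B$ is singular, and the same argument applies after we delete its last row and column. So $B$ has corank $1$. Finally, $\#I=\lfloor m/2\rfloor$ is even exactly when $n\equiv\pm1\pmod8$.
\end{proof}

\section{Theta lifts and the proof of Theorem \ref{thm:converse}}
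\label{sec:converse}

Fix an isomorphism $\C\cong\bar\Q_2$, and put $g=m+1$. Let $\Pi$ be the base change to $K$ of the unitary cuspidal representation attached to $\Sym^nE$ \cite{NT,AC}. It is self-dual, conjugate self-dual, and tempered, and it is cuspidal because $W|_{G_K}$ is irreducible. Throughout this section we assume that $L(m,\Sym^nE)=0$, so that $L(\frac12,\Pi)=0$.

\subsection{A holomorphic cusp form}
Let $G=\mathrm U(g,g)$ be the unitary group for $K/\Q$ of the matrix $\left(\begin{smallmatrix}0&1_g\\-1_g&0\end{smallmatrix}\right)$, and let $Q$ be its Siegel parabolic subgroup. For a split prime $w$ above $q$, we identify $G(\Q_q)$ with $\GL_{2g}(K_w)$. By {\it weight $k$}, we mean the $k$-th power of the automorphy factor
\[
j(\beta,Z):=\det(\beta)^{-1}\det(\beta_3Z+\beta_4)^2,\qquad\beta=\begin{pmatrix}\beta_1&\beta_2\\\beta_3&\beta_4\end{pmatrix},
\]
on the Hermitian upper half-space. For $k\geq g$, the holomorphic cusp forms of weight $k$ generate the discrete series with infinitesimal character $\{\pm(k-i+\frac12):1\leq i\leq g\}$.

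\begin{lemma}
\label{lem:theta}
There is a cuspidal automorphic representation $\tau$ of $G$, unramified outside $7D$, such that $\tau_\infty$ is generated by a holomorphic vector of weight $m$, and $\tau_w$ is the normalized induction $\Pi_w\times1_{\GL_2}$ at each split prime $w$.
\end{lemma}

\begin{proof}
The parameter of $\Pi_\infty$ is the sum of the distinct characters $(z/\bar z)^{j/2}$ with $j$ odd and $|j|\leq n$, so $\Pi$ is conjugate symplectic. Let $\mathrm U(2m)$ be the unitary group of $\sum z_i\bar z_i$. Since $\Pi$ is cuspidal, the multiplicity formula \cite[Theorem 1.7.1]{KMSW} says that every member of the global packet of $\Pi$ on $\mathrm U(2m)$ is automorphic. Choose a member $\pi$ that is unramified outside $7D$. It is tempered, $\pi_\infty$ is trivial, and $\pi_w=\Pi_w$ at split primes.

Consider the theta lifts of $\pi$ to the groups $\mathrm U(a,a)$, with trivial splitting characters. By the Rallis inner product formula \cite{Ya}, a first nonzero lift with $a<m$ would force $L(s,\Pi)$ to have a pole, and one with $a=m$ would force $L(\frac12,\Pi)\neq0$. These lifts therefore vanish, and the lift to $G$ is cuspidal. By \cite[Theorem 1.3]{GQT}, inner products of lifts to $G$ are given by $L(\frac32,\Pi)\neq0$ times a product of normalized local doubling integrals.

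At the real place, the group is compact and $\pi_\infty$ is trivial, so the integral attached to the Gaussian is a volume. At a finite place, the integral is nonzero for some data exactly when the local theta lift is nonzero \cite[Section 11]{GQT}. At a split prime, the local lift is the irreducible representation $\Pi_w\times1_{\GL_2}$ \cite{Mi}. At a nonsplit prime, $E$ has potentially good reduction, so the parameter of $\pi$ has trivial monodromy. By \cite[Theorem 4.1]{AG}, its first occurrences in the two even Witt towers are then in dimensions $2m$ and $2m+2$. In particular, its local lift to $G$ is nonzero.

Thus the global lift is nonzero, even with unramified data outside $7D$. For a suitable additive character, the Gaussian gives a holomorphic vector of weight $m$. By Howe duality, any irreducible constituent of the lift has the stated properties.
\end{proof}

We choose a level $\KK=\prod\KK_q\subset G(\hat\Z)$ as follows. At $2$, it is the Siegel parahoric subgroup. At $7$, it is small enough to fix a vector of $\tau_7$. At $q\mid D$, we pick $w\mid q$ and take the matrices in $\GL_{2g}(\OO_w)$ with last row $(0,\ldots,0,1)\bmod w^{2m}$. This group fixes a vector of $\tau_w$, because $\Pi_w$ has conductor exponent $2m$ \cite{JPSS}. Elsewhere, $\KK_q=G(\Z_q)$.

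Let $S_k$ be the space of holomorphic cusp forms of weight $k$ and level $\KK$. Put $\mathbf t=\mathrm{diag}(\varpi1_g,\bar\varpi^{-1}1_g)\in G(\Q)$, and define
\[
U:=2^{gk-g^2}\,[\KK_2\,\mathbf t\,\KK_2],\qquad h_k:=k+(k-1)+\cdots+(k-m).
\]
Consider an irreducible representation of $\GL_{2g}(K_v)$ with $\KK_2$-fixed vectors, and let $\alpha_1,\ldots,\alpha_{2g}$ be the values at $2$ of the unramified characters in its cuspidal support. By the theory of the Jacquet module, each eigenvalue of $U$ has the form
\begin{equation}
\label{eqn:U}
2^{h_k}\prod_{i\in J}(2^{-1/2}\alpha_i),\qquad\#J=g.
\end{equation}
For $\tau_v$, the numbers $2^{-1/2}\alpha_i$ are $2^{-a}u^{2a-1}$ for $1-m\leq a\leq m$, together with $1$ and $2^{-1}$. The normalized Jacquet module of $1_{\GL_2}$ is $|\cdot|^{-1/2}\otimes|\cdot|^{1/2}$. By the geometric lemma, the choice of $J$ consisting of $1$ and the terms with $a\geq1$ does occur. Hence $\tau$ contains a nonzero $F_0\in S_m$ with $UF_0=u^{m^2}F_0$.

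\subsection{Galois representations in large weight}
Let $k\geq g$, and let $\tau'$ be a cuspidal representation contributing to $S_k$. By \cite[Theorem 2.3.3]{ACC}, after a Tate twist, there is a continuous semisimple representation $\rho\colon G_S\to\GL_{2g}(\bar\Q_2)$ with the following properties. At each split prime $w$, including $v$ and $\bar v$, its Frobenius-semisimple Weil--Deligne representation is the Langlands parameter of $\tau'_w\otimes|\det|^{1/2}$. At $v$ and $\bar v$, it is de Rham with Hodge--Tate weights $k-i$ and $1-k+i$ for $0\leq i\leq m$. By the Chebotarev density theorem, $\rho^c\cong\rho^\vee(1)$.

\begin{lemma}
\label{lem:local}
Suppose that $U$ has a unit eigenvalue $u'$ on the forms of $\tau'$ in $S_k$. Let $\chi_v$ be the product of $\epsilon^{h_k}$ and the unramified character of $G_v$ sending geometric Frobenius to $u'$. Let $\chi_{\bar v}$ be the conjugate by $c$ of $\epsilon^g\chi_v(\det\rho)^{-1}|_{G_v}$. The following are true.
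\begin{enumerate}
\item For $w\in\{v,\bar v\}$, there is a $G_w$-stable subspace of dimension $g$ with determinant $\chi_w$.
\item For $w\mid D$, the inertia group $I_w$ fixes a subspace of dimension $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The representation $\rho|_{G_v}$ is semistable. By \eqref{eqn:U}, some $g$ of its crystalline Frobenius eigenvalues have product $2^{-h_k}u'$. Since $h_k$ is the sum of the $g$ largest Hodge--Tate weights, the Newton polygon meets the Hodge polygon at its $g$-th vertex. These eigenvalues are therefore the $g$ of least slope. They span a weakly admissible submodule, which gives the subspace at $v$. Its annihilator gives the subspace at $\bar v$.

For Part 2, by duality it suffices to treat the prime $w$ used to define $\KK_q$. The standard module of $\tau'_w$ has a $\KK_q$-fixed vector. Twisting its inducing data by unramified characters in general position makes it irreducible and generic, and changes neither its conductor nor its restriction to $\GL_{2g}(\OO_w)$. By \cite{JPSS}, the conductor exponent of $\rho|_{G_w}$ is at most $2m=2g-2$. This exponent is at least $2g-\dim\rho^{I_w}$.
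\end{proof}

\subsection{A $2$-adic family}
We produce congruences by multiplying by a form that is $1$ modulo $2$, as in Taylor's work on forms of low weight \cite{Ta}. Let $\A^{(2)}$ denote the finite adeles away from $2$. A form $F$ of weight $k$ and level $\KK$ has Fourier expansions
\[
F(Z,b)=\sum_Ta_F(T,b)\,e^{2\pi i\,\mathrm{tr}(TZ)},\qquad b\in G(\A^{(2)}),
\]
which determine it by weak approximation. Put $\|F\|=\sup_{T,b}|a_F(T,b)|_2$. Since $K$ has class number one, the Iwasawa decomposition gives
\begin{equation}
\label{eqn:iwasawa}
G(\A^{(2)})=Q(\Z_{(2)})\prod_{q\neq2}G(\Z_q).
\end{equation}
Translating $b$ on the left by $\beta\in Q(\Z_{(2)})$ permutes the coefficients and multiplies them by roots of unity and by $j(\beta,Z)^k\in\Z_{(2)}^\times$. So only finitely many $b$ matter. By the $q$-expansion principle (see \cite[Sections 9 and 10]{Sh}), $S_k$ and its Hecke operators are defined over a number field, and $S_k$ is spanned by forms whose coefficients are algebraic with bounded denominators. Thus $\|\cdot\|$ is a norm on $S_k$.

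Hecke operators at odd primes are sums of right translations in $b$. Summing over the $2^{g^2}$ cosets in the definition of $U$, and using $j(\mathbf t,Z)=2^{-g}$, we also find that
\[
a_{UF}(T,b)=a_F(2T,\mathbf t^{-1}b).
\]
All of these operators therefore have norm at most $1$, and they act on coefficients by formulas that do not involve $k$.

Let $\Theta$ be the theta series of an even unimodular positive definite Hermitian lattice. It is a modular form of some weight $k_0>0$ for $G(\Z)$ \cite{CR}. Its constant term is $1$, and its other coefficients are even, since $-1$ acts freely on nonzero tuples of lattice vectors. By \eqref{eqn:iwasawa}, the cusp forms $F_N:=F_0\Theta^{2^N}$ of weight $k_N:=m+2^Nk_0$ satisfy
\begin{equation}
\label{eqn:congruence}
|a_{F_N}(T,b)-a_{F_0}(T,b)|_2\leq2^{-N}\|F_0\|\qquad\text{for all }T,b.
\end{equation}
We use only those $N\geq1$ with $k_N>2m+1$.

Let $\mathcal H$ be the polynomial ring over $\Z_2$ in $U$, the standard spherical Hecke operators at the split primes outside $S$, and an operator that acts in weight $k$ as $5^k$. Let $x\colon\mathcal H\to\Z_2$ be the system of eigenvalues of $F_0$. Let $\T'$ be the closure of the image of $\mathcal H$ in $\prod_N\mathrm{End}(S_{k_N})$. This is a profinite ring. If $R\in\mathcal H$ annihilates $S_{k_N}$, then $x(R)\equiv0\pmod{2^N}$ by \eqref{eqn:congruence}. Hence $x$ extends continuously to $\T'$, and it factors through one local factor of $\T'$.

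We call the systems of eigenvalues on the $S_{k_N}$ that belong to this factor {\it classical points}. At each of them, the eigenvalue of $U$ is a unit. Let $\T$ be the quotient of the factor by the ideal of elements that vanish at all classical points. This ideal is nilpotent. Indeed, on each cuspidal representation, all generators except $U$ act as scalars, and the $\KK_2$-fixed space of the component at $2$ has dimension at most $(2g)!$. Thus $x$ is a point of the reduced ring $\T$, in which the classical points are Zariski dense.

By the Chebotarev density theorem, the characteristic polynomials of the representations $\rho_y$ at the classical points $y$ glue to a continuous determinant of $G_S$ with values in $\T$ \cite[Example 2.32]{Ch}. Its coefficients and two further elements generate $\T$ topologically. Therefore $\T$ is a complete Noetherian local ring \cite[Proposition 3.7]{Ch}. By Lemma \ref{lem:theta}, the specialization of the determinant at $x$ is that of
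\[
W\oplus1\oplus\epsilon.
\]
Since $\T$ contains $U$ and the weight operator, the characters $\chi_v$ and $\chi_{\bar v}$ also glue to characters with values in $\T^\times$. At $x$, they are conjugate to each other, and $\chi_v=\epsilon^{m(m+1)/2}\nu^{m^2}$.

\begin{lemma}
\label{lem:unique}
The $2g$ constituents of $(W\oplus1\oplus\epsilon)|_{G_v}$ are distinct. The only $g$ of them with product $\epsilon^{m(m+1)/2}\nu^{m^2}$ are $1$ and the constituents of $W^+$.
\end{lemma}

\begin{proof}
The characters $\epsilon$ and $\nu$ are multiplicatively independent. The exponent of $\nu$ can reach $m^2$ only if we take exactly those characters \eqref{eqn:chars} with $a\geq1$. The exponent of $\epsilon$ then determines the last character.
\end{proof}

By conjugation, the corresponding statement holds at $\bar v$.

\subsection{Construction of the extension}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
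Choose a minimal prime of $\T$ contained in $\ker x$. Let $A$ be the normalization of the quotient in a sufficiently large finite extension of its fraction field. Then $A$ is finite over $\T$. We lift $x$ to a point of $A$, and we note that the lifts of the classical points are dense in $\mathrm{Spec}\,A$.

Over the fraction field of $A$, our determinant comes from a sum $\rho=\bigoplus\rho_i$ of absolutely irreducible representations. Since $A$ is normal, the characteristic polynomials on any subquotient of $\rho$, or of its restriction to a subgroup, have coefficients in $A$. By semisimplicity, the matrix entries of $\rho$ are linear combinations of finitely many functions $\sigma\mapsto\mathrm{tr}\,\rho(\sigma\sigma_j)$, so they have bounded denominators. We can therefore choose $f\neq0$ in $A$ such that the image of each $\rho_i$ spans a full matrix algebra over $A[1/f]$. At a classical point $y$ with $f(y)\neq0$, the specialization of $\rho$ is then semisimple, so it is $\rho_y$.

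Both conclusions of Lemma \ref{lem:local} are closed conditions, because Grassmannians are proper. They therefore hold at every point of $\mathrm{Spec}\,A[1/f]$, after a finite extension of the residue field. Enlarging $A$, we may assume that they hold over its fraction field.

Let $\rho_1$ be the constituent whose specialization at $x$ contains the trivial character. We claim that $\dim\rho_1>1$. Suppose that $\rho_1$ is a character, and let $w\in\{v,\bar v\}$. By Lemma \ref{lem:unique}, the quotient of $\rho|_{G_w}$ by the subspace with determinant $\chi_w$ has no trivial constituent at $x$. So $\rho_1|_{G_w}$ is a constituent of that subspace. At a classical point $y$ of weight $k$, the character $\chi_w$ has Hodge--Tate weight $h_k$, so the subspace carries the $g$ largest weights. Thus $\rho_1$ specializes to an algebraic Hecke character with weights at least $k-m$ at both $v$ and $\bar v$. Its value on geometric Frobenius at an unramified split prime of norm $q$ has complex absolute value at most $q^{m-k}$. On the other hand, the Satake parameters of a unitary representation of $\GL_{2g}$ have absolute value at least $q^{1/2-g}$, so the Frobenius eigenvalues of $\rho_y$ have absolute value at least $q^{-g}$. This gives $k\leq2m+1$, contrary to our choice of weights. The claim follows.

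The weight operator takes the value $5^m$ at $x$ and at no classical point, so the prime $\ker x$ of $A$ is nonzero. In the localization of $A$ at this prime, choose a prime of coheight one that does not contain $f$. Normalizing and completing the quotient gives a homomorphism $A\to\LL'[[z]]$, with $\LL'/\Q_2$ finite, which reduces to $x$ modulo $z$ and does not kill $f$. We now regard $\rho$ as a representation over $\LL'((z))$. After a finite extension of this field, it satisfies both conclusions of Lemma \ref{lem:local}. Our description of the matrix entries shows that stable lattices exist, and that $G_S$ acts continuously on their reductions modulo $z$.

The image of $\LL'[[z]][G_S]$ under $\rho_1$ is a finite algebra. Lift a primitive idempotent belonging to its trivial simple module, and let $\Lambda_1$ be the module generated by a nonzero vector in the image of this idempotent. Since $\rho_1$ is irreducible, $\Lambda_1$ is a lattice, and the trivial representation is its only simple quotient. Since $\dim\rho_1>1$, the reduction of $\Lambda_1$ has a quotient $\mathcal E$ that is a nonsplit extension
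\[
0\to\mathcal E'\to\mathcal E\to1\to0,\qquad\mathcal E'\in\{W,\epsilon\}.
\]
Add stable lattices in the other $\rho_i$ to obtain a lattice in $\rho$. Its reduction $\bar\Lambda$ has constituents $W$, $1$, and $\epsilon$, and it surjects onto $\mathcal E$. Intersecting the subspaces of Lemma \ref{lem:local} with the lattice, we see that both conclusions of that lemma hold for $\bar\Lambda$.

By Lemma \ref{lem:unique}, the distinguished $G_v$-stable subspace of $\bar\Lambda$ consists of $1$ and the constituents of $W^+$. As $\bar\Lambda|_{G_v}$ is multiplicity free, the image of this subspace in $\mathcal E$ has exactly those of its constituents that occur in $\mathcal E$. The same holds at $\bar v$.

Suppose that $\mathcal E'=\epsilon$. Then this image splits $\mathcal E$ at $v$, and likewise at $\bar v$. For $w\mid D$, the representation $W|_{I_w}$ has no trivial constituent, so the two trivial constituents of $\bar\Lambda|_{I_w}$ both lie in $\bar\Lambda^{I_w}$. Hence $\bar\Lambda^{I_w}$ surjects onto $\mathcal E$, and $\mathcal E$ is unramified at $w$. By Kummer theory, the class of $\mathcal E$ lies in $\OO_{K,S}^\times\otimes\LL'$, and it has valuation zero at every prime other than $\theta$. It is thus a multiple of the class of $\theta$. But $\theta$ has infinite order in $\Z_2^\times$, and the class is trivial at $v$. So the class is zero, which is a contradiction.

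Therefore $\mathcal E'=W$, and $\mathcal E$ gives a nonzero class in $H^1(G_S,W)\otimes\LL'$. The image of the distinguished subspace is an extension of $1$ by $W^+$, so the localization of the class at $v$ lies in $H^+\otimes\LL'$. The same argument applies at $\bar v$. By \eqref{eqn:selmer}, we conclude that $H^1_f(K,W)\neq0$.
\end{proof}

\section{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:main}}
\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The curve does not have CM by Lemma \ref{lem:curve}. The functional equation shows that (1) implies (2), and Lemma \ref{lem:sign} shows that (2) and (3) are equivalent. If (3) holds, then $H^1_f(K,W)=0$ by Theorem \ref{thm:selmer}, and Theorem \ref{thm:converse} gives (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The polynomial $\ell=7168k^2+168k+1$ has nonzero discriminant and no fixed prime divisor, so it takes infinitely many squarefree values \cite{Ricci}. Different values give different $j$-invariants by Lemma \ref{lem:curve}. Odd symmetric powers are symplectic, so their central values are nonnegative by \cite{LR}. The first claim now follows from Theorem \ref{thm:main}.

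For the example, take $r=-253$, so that $\ell=7001$ is prime and no $\omega_j$ is needed. Let $\kappa=-5+6\theta$ and $\mu=-1+2\theta$, which have norms $277$ and $29$. Condition (i) holds because $\theta\equiv3\pmod{v^3}$ and $\theta\equiv5\pmod{\bar v^3}$. Modulo $\theta$, we have $\kappa\equiv2$ and $\mu\equiv-1$, which are a square and a nonsquare, respectively. Modulo $\kappa$, we have $\theta\equiv47$, so $(t,\bar t)\equiv(149,-148)$, and both are nonsquares modulo $277$. Modulo $\mu$, we have $\theta\equiv15$, so
\[
(t,\bar t,\kappa,\bar\kappa)\equiv(17,13,-2,-8),
\]
and only $13$ is a square modulo $29$. Conditions (ii) and (iii) follow by reciprocity. Thus $D=29\cdot277\cdot7001$ is admissible, and $E_{-253,D}$ is isomorphic to the stated curve.
\end{proof}

\end{document}
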